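\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Span{{\operatorname{Span}}}
\def\Ker{{\operatorname{Ker}}}
\def\Fac{{\mathcal{F}}}
\def\B{{\mathcal{B}}}

\begin{document}

\title[Growth of algebras, nil algebras and prime algebras]{The growth functions of algebras, nil algebras and prime algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenfeld showed that there are arbitrarily rapid increasing submultiplicative functions which are not equivalent to the growth of any finitely generated algebra. We find all such `holes': a function is equivalent to a super-linear growth function if and only if it satisfies two explicit inequalities. It follows that every increasing submultiplicative $f$ is realizable up to the additive error $f^\varepsilon+n^2$. This is optimal, because entire intervals of arbitrarily rapid functions contain no growth function.

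We then consider the conjecture of Alahmadi, Alsulami, Jain and Zelmanov that algebras, nil algebras and primitive algebras have the same super-linear growth functions. We prove the nil part over countable fields, and up to an arbitrarily slow super-quadratic additive error over all fields. In particular, there are nil algebras of quadratic growth over every countable field, and of Gelfand--Kirillov dimension two over every field. We disprove the primitive part, and determine the growth functions of prime and of primitive algebras by means of a sharp two-sided isoperimetric inequality.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Growth functions}
Let $A$ be an associative algebra over a field $F$, generated by a finite-dimensional subspace $V$. Its growth function is:
$$\gamma_A(n)=\dim_F\left(F+V+\cdots+V^n\right).$$
As in \cite{BZ,G1}, we write $f\preceq g$ if there is $C\in\mathbb{N}$ with $f(n)\leq g(Cn)$ for all $n$, and we call $f,g$ \textit{equivalent}, $f\sim g$, if $f\preceq g\preceq f$. The class of $\gamma_A$ does not depend on $V$. Allowing $f(n)\leq Cg(Cn)$ instead gives the coarser relation of \textit{bi-Lipschitz equivalence}. We call a function, or an algebra with this growth function, \textit{super-linear} if the function is not $O(n)$.

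If $A$ is infinite-dimensional then $\gamma_A$ is increasing and submultiplicative. By Bergman's gap theorem it is either linear or at least quadratic. This paper is concerned with the converse problem, for algebras in general and for nil and prime algebras.

\subsection{The space of growth functions}
Smoktunowicz and Bartholdi \cite{SB} realized every increasing submultiplicative function up to a polynomial factor. Bell and Zelmanov \cite{BZ} proved that the super-linear growth classes are exactly the classes containing \textit{some} function whose discrete derivative $f'(n)=f(n)-f(n-1)$ satisfies $f'(n)\geq n+1$ and $f'(m)\leq f'(n)^2$ for $n\leq m\leq 2n$. These conditions are not preserved by equivalence, so they do not decide whether a given function is realizable. In answer to a question of Zelmanov, Greenfeld proved:

\begin{thm}[{\cite[Theorem~1.3]{G1}}]\label{holes}
For every subexponential function $g$ there is an increasing submultiplicative function $f\succeq g$ which is not equivalent to the growth of any finitely generated algebra.
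\end{thm}

He also showed that there is always a growth function between $f(n)$ and $nf(n)$, and suggested that growth functions admit no characterization in asymptotic terms. Recently he proved that the holes disappear under bi-Lipschitz equivalence: in that sense, every increasing submultiplicative $f\succeq n^2$ is realizable \cite[Theorem~1.2]{G2}. Our first result determines the holes exactly.

\begin{thm}\label{char}
A non-decreasing function $f\colon\mathbb{N}\rightarrow[1,\infty)$ is equivalent to the growth of a finitely generated super-linear algebra if and only if there is an integer $C\geq 2$ such that for all $m,n\geq 1$:
\begin{equation}\tag{G}\label{G}
f(Cn)-f(n)\geq n^2\qquad\text{and}\qquad f(mn)-f(n)\leq\bigl(f(Cn)-f(n)\bigr)^m .
\end{equation}
\end{thm}

The test applies to $f$ itself, and no representative of its class has to be chosen. It lets us replace the linear factor of \cite{G1} and the constant factor of \cite{G2} by an optimal additive error term.

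\begin{thm}\label{gaps}\
\begin{enumerate}
\item Let $f\colon\mathbb{N}\rightarrow\mathbb{N}$ be increasing and submultiplicative, and let $\varepsilon>0$. Then some finitely generated algebra $A$ satisfies:
$$f\preceq\gamma_A\preceq f+f^\varepsilon+n^2.$$
\item Let $g\colon\mathbb{N}\rightarrow[1,\infty)$ be subexponential. Then there is an increasing submultiplicative $f\colon\mathbb{N}\rightarrow\mathbb{N}$, with $f\succeq g$, $f'(n)\geq n+1$ and $f(n)\leq 3^n$, such that no finitely generated algebra $A$ satisfies:
$$f\preceq\gamma_A\preceq f+g.$$
\end{enumerate}
\end{thm}

Part (2) widens the holes of Theorem \ref{holes} to intervals. Applied with $g(n)+3^{n\varepsilon(n)}+n^2$ in place of $g$, it shows that $\varepsilon$ in (1) cannot be replaced by any function $\varepsilon(n)\rightarrow 0$, even for arbitrarily rapid $f$. The term $n^2$ is forced by Bergman's theorem.

\subsection{Realization within restricted classes}
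The following conjecture was posed in \cite{AAJZ}; see also \cite[Conjecture~1.5]{G1}.

\begin{conj}[Alahmadi--Alsulami--Jain--Zelmanov]\label{conj}
Up to equivalence, finitely generated algebras, finitely generated nil algebras and finitely generated primitive algebras have the same super-linear growth functions.
\end{conj}

We begin with nil algebras. Golod's examples \cite{Golod} grow exponentially. Over countable fields, Lenagan and Smoktunowicz \cite{LS} constructed infinite-dimensional nil algebras of finite Gelfand--Kirillov dimension, and with Young \cite{LSY} they lowered the bound to three. They asked in \cite{LSY} whether dimension two or quadratic growth is possible, and whether finite dimension is possible over an uncountable field. Over arbitrary fields, Bell and Young \cite{BY} obtained arbitrarily slow super-polynomial upper bounds. Greenfeld and Zelmanov \cite{GZ} approximated every growth function by that of a nil algebra, up to an arbitrarily slow distortion of the argument and a polynomial factor (a super-polynomial one if $F$ is uncountable).

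For $f$ and $C$ as in \eqref{G}, put:
\begin{equation}\label{mu}
\Delta(n)=f(Cn)-f(n),\qquad \mu(n)=\min_{m\geq n}\Delta(m).
\end{equation}
Thus $\mu(n)\geq n^2$.

\begin{thm}\label{nil}
Let $f$ satisfy \eqref{G}.
\begin{enumerate}
\item If $F$ is countable, or if $\mu(n)/n^2$ is unbounded, then $f$ is equivalent to the growth of a finitely generated graded nil $F$-algebra.
\item For every field $F$ and every $\omega\colon\mathbb{N}\rightarrow[1,\infty)$ tending to infinity, there is a finitely generated graded nil $F$-algebra $A$ with $f\preceq\gamma_A\preceq f+\omega(n)n^2$.
\end{enumerate}
In particular, there are nil algebras of quadratic growth over every countable field, and nil algebras of Gelfand--Kirillov dimension two over every field.
\end{thm}

We do not know whether the hypothesis in (1) can be dropped. In particular, we leave open the existence of a nil algebra of exactly quadratic growth over an uncountable field.

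We turn to primitive algebras. In \cite{G1}, every growth function $f$ is approximated by that of a primitive algebra up to a factor of $n^2$, and the primitive part of Conjecture \ref{conj} is refuted for \textit{graded} algebras. The growth of prime monomial algebras is described in \cite{GMZ}, and $n^2f(n)$ is realized by simple algebras, up to bi-Lipschitz equivalence, in \cite{GLMZ}. Without a grading, the obstruction comes from the following analog of the Loomis--Whitney inequality.

\begin{thm}\label{iso}
Let $A$ be a super-linear prime algebra, generated by a finite-dimensional subspace $V\ni 1$. Then every finite-dimensional subspace $W\subseteq A$ satisfies:
$$\dim W\leq\dim(VW/W)\cdot\dim(WV/W).$$
\end{thm}

This turns out to be the only obstruction.

\begin{thm}\label{prime}
Let $f\colon\mathbb{N}\rightarrow\mathbb{N}$ be increasing and submultiplicative. Then $(\sqrt f+n)^2$ is equivalent to the growth of a finitely generated primitive algebra, and $(\sqrt f+n)^2\preceq\gamma_A$ for every super-linear prime algebra $A$ with $f\preceq\gamma_A$. Hence, for super-linear $f$, the following are equivalent:
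\begin{itemize}
\item $f$ is equivalent to the growth of a prime algebra;
\item $f$ is equivalent to the growth of a primitive algebra;
\item $f\sim(\sqrt f+n)^2$.
\end{itemize}
\end{thm}

\begin{cor}\label{cor}\
\begin{enumerate}
\item Conjecture \ref{conj} fails over every field. For every subexponential $g$ there is a finitely generated nil algebra whose growth is $\succeq g$ and is not equivalent to the growth of any prime algebra.
\item Every increasing submultiplicative $f\succeq n^2$ is bi-Lipschitz equivalent to the growth of a primitive algebra. It is also bi-Lipschitz equivalent to the growth of a nil algebra, except possibly when $F$ is uncountable and $f=O(n^2)$.
\end{enumerate}
\end{cor}

Section \ref{sec:words} collects the combinatorial tools, and Section \ref{sec:tower} constructs the substitutions behind our nil algebras. The realization results are proved in Section \ref{sec:realizing}, the gaps are constructed in Section \ref{sec:gaps}, and Section \ref{sec:prime} treats prime algebras.

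\section{Growth, sparse words and factors of polynomials}\label{sec:words}

\subsection{Algebras}
All algebras are finitely generated. They are unital, except for nil algebras, whose growth is computed in the unital hull. (The unital hull of a prime algebra without an identity is prime, so nothing is lost.) We write $\dim$ for $\dim_F$. To prove $f\preceq g$ for non-decreasing unbounded functions, it suffices to check $f(n)\leq g(Cn)$ when $n$ is a large power of two.

We use two standard facts about a growth function $\gamma$. First, $\gamma'(n)$ counts the words of length $n$ in a language closed under taking subwords. Covering a word by $t$ subwords of length $n$ gives (see \cite[Remark~4.1]{G1}):
\begin{equation}\label{subm}
\gamma'(k)\leq\gamma'(n)^t\qquad\text{for } n\leq k\leq tn.
\end{equation}
Second, if $\gamma$ is super-linear then $\gamma'(n)\geq n+1$ for all $n$. This is the precise form of Bergman's theorem; see the proof of \cite[Theorem~2.5]{KL}.

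\subsection{Sparse words}
A word in $x,y$ is \textit{$d$-sparse} if any two occurrences of $y$ in it are at distance at least $d$. Filling up a prescribed function with sparse words is the method of \cite{BZ}; see also \cite[Section~3]{G2}.

Let $s(d,n)$ be the number of $d$-sparse words of length at most $n$. For $n\geq 1$, at most $3n^2$ words of length $\leq n$ contain at most one $y$, so:
\begin{equation}\label{sparse0}
s(d,n)\leq 3n^2\qquad\text{for } 1\leq n\leq d.
\end{equation}
If $2d\mid N$, let $\B(d,N)$ be the set of words of length $N$ which are concatenations of blocks $x^iyx^{2d-1-i}$ with $0\leq i<d$. These words are $d$-sparse, and there are $d^{N/2d}$ of them.

\begin{lem}\label{sparse}
Let $\beta_1,\beta_2,\dots$ be real numbers with $\beta_k\geq 2^k$ and $\beta_{k+1}\leq\beta_k^2$. There exist powers of two $L$ and $4\leq d_1\leq d_2\leq\cdots$ such that, with $\ell_k=L2^k$:
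\begin{enumerate}
\item $2d_k\mid\ell_k$ and $d_k^{\ell_k/4d_k}\geq\beta_k^2$;
\item If $d_k<2^k$ then $2^k\leq\beta_k^{1/8}$ and $s(d_k,2^k)\leq\beta_k^{1/2}$;
\item If $2^{-k}\log_2\beta_k\rightarrow 0$ then $d_k\rightarrow\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
The sequence $h_k=2^{-k}\log_2\beta_k$ is non-increasing, and $\eta(d)=(\log_2d)/d$ decreases for $d\geq 4$. Let $d_k\geq 4$ be the least power of two with $\eta(d_k)\leq h_k/8$. This sequence is non-decreasing and satisfies (3).

Since $\eta(2^{k+6})\leq k2^{-k}/8\leq h_k/8$, we have $d_k\leq 2^{k+6}$. Either $d_k=4$ and $\eta(d_k)=1/2$, or $\eta(d_k)\geq\eta(d_k/2)/2>h_k/16$. So $\eta(d_k)\geq h_k/B$ for $B=\max\{16,2h_1\}$, and (1) holds for any power of two $L\geq 8B$.

Suppose that $d=d_k<n=2^k$, and put $Z=d^{n/d}=2^{n\eta(d)}$. Then $n=2^{n\eta(n)}\leq Z\leq\beta_k^{1/8}$. Any $d$ consecutive letters of a $d$-sparse word include at most one $y$. Hence $s(d,n)\leq(n+1)(d+1)^{n/d}\leq Z^4$, proving (2).
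\end{proof}

\subsection{Factors of polynomials}
We need a linear version of a hereditary language. Let $R=F\langle x,y\rangle$, let $R_+$ be the ideal generated by $x,y$, and let $\langle\cdot,\cdot\rangle$ be the bilinear form for which the words are orthonormal. The \textit{factors} of $h\in R$ are the elements:
$$u^{-1}hv^{-1}=\sum_w\langle h,uwv\rangle w,$$
where $u,v$ are words, possibly empty, and $w$ runs over all words. For a set $S$ of homogeneous elements, or a graded subspace $S$, let $\Fac(S)$ be the span of all factors of its elements. Since $\langle ugv,h\rangle=\langle g,u^{-1}hv^{-1}\rangle$, the space $\Fac(S)^\perp$ is a graded ideal. The algebra $A_S=R/\Fac(S)^\perp$ has growth function:
$$\gamma_S(n)=\dim\Fac(S)_{\leq n}.$$
Note that $\gamma_{S\cup S'}\leq\gamma_S+\gamma_{S'}$, and that $A_S$ is monomial if $S$ consists of words. We denote the image of $R_+$ in $A_S$ by $A_S^+$.

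For non-zero homogeneous $h$, put $\|h\|=\dim\Span\{u^{-1}h : |u|\geq 1\}$. Then $\|h\|+1$ is the rank of the matrix $(\langle h,uv\rangle)_{u,v}$, so also $\|h\|=\dim\Span\{hv^{-1} : |v|\geq 1\}$.

\begin{lem}\label{norm}
For non-zero homogeneous $g,h$ we have $\|gh\|\leq\|g\|+\|h\|$ and $\dim\Fac(h)\leq(\|h\|+1)^2$.
\end{lem}

\begin{proof}
If $|u|\leq\deg g$ then $u^{-1}(gh)=(u^{-1}g)h$. Otherwise $u^{-1}(gh)$ is a scalar multiple of $u_0^{-1}h$ for a non-empty suffix $u_0$ of $u$. This gives the first inequality.

Choose $\|h\|+1$ words $u_i$ such that the $u_i^{-1}h$ span all $u^{-1}h$, and likewise words $v_j$ on the right. Deletion on the left commutes with deletion on the right, so the elements $u_i^{-1}hv_j^{-1}$ span $\Fac(h)$.
\end{proof}

\subsection{Substitutions}

\begin{defn}
Let $q$ be a power of two. A \textit{light substitution of degree $q$} is an endomorphism $\varphi$ of $R$ such that $\varphi(x),\varphi(y)$ are linearly independent, homogeneous of degree $q$, and $\|\varphi(x)\|,\|\varphi(y)\|<2q$.
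\end{defn}

The identity is light. A light substitution is injective, since in each degree it is a tensor power of an injective linear map.

\begin{lem}\label{subst}
Let $\varphi$ be a light substitution of degree $q$, and let $S$ be a set of homogeneous elements. Then:
$$\gamma_{\varphi(S)}(n)\leq 24q^2\gamma_S(\lfloor n/q\rfloor).$$
Moreover, the homogeneous elements of $\Fac(\varphi(S))$ of degree at least $2q$ lie in the ideal generated by $\varphi(x),\varphi(y)$.
\end{lem}

\begin{proof}
Put $a=\varphi(x)$, $b=\varphi(y)$. Let $U$ be spanned by all $u^{-1}a,u^{-1}b$, and $U'$ by all $au^{-1},bu^{-1}$, with $|u|\geq 1$. Both spaces contain $1$, lie in degrees less than $q$, and have dimension at most $4q$.

Consider a non-zero factor $u^{-1}\varphi(h)v^{-1}$ with $h\in S$. Put $i=\lceil|u|/q\rceil$ and $i'=\lceil|v|/q\rceil$. If $i+i'>\deg h$ then both cuts fall inside the same block of length $q$. The factor then lies in $\Fac(\{a,b\})$, whose dimension is at most $8q^2$ by Lemma \ref{norm}. Otherwise $h=\sum w(w^{-1}hw'^{-1})w'$, summed over the words $w,w'$ of lengths $i,i'$, and:
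$$u^{-1}\varphi(h)v^{-1}=\sum\bigl(u^{-1}\varphi(w)\bigr)\,\varphi(w^{-1}hw'^{-1})\,\bigl(\varphi(w')v^{-1}\bigr)\in U\varphi(\Fac(S))U'.$$
Therefore $\Fac(\varphi(S))_{\leq n}\subseteq\Fac(\{a,b\})+U\varphi(\Fac(S)_{\leq n/q})U'$, which gives the bound. A factor of degree at least $2q$ is of the second kind, and its middle terms have positive degree.
\end{proof}

\section{Substitutions forcing nilpotency}\label{sec:tower}

\subsection{The powers of an element}
All powers of an element are controlled by a single matrix representation. This is an instance of the linear representation of rational series \cite{BR}.

\begin{lem}\label{rho}
For every non-zero $g\in R_+$ there exist $d$ and an $F$-algebra homomorphism $\rho_g\colon R\rightarrow M_d(F[\lambda])$ such that all powers of $g$ are orthogonal to $\Ker\,\rho_g$.
\end{lem}

\begin{proof}
Consider $G=\sum_{N\geq 0}\lambda^Ng^N$, an invertible non-commutative power series in $x,y$ over $F[\lambda]$. The elements $uG$, for words $u$ with $|u|<\deg g$, form a basis of a free $F[\lambda]$-module $E$. For a letter $z$ we have $z^{-1}(uG)=(z^{-1}u)G$ if $u\neq 1$, and $z^{-1}G=\lambda(z^{-1}g)G$ because $G=1+\lambda gG$. So $H\cdot w=w^{-1}H$ defines a right action of $R$ on $E$. Let $\rho_g$ be its matrix form. For $h\in R$, the constant term of $G\cdot h$ is $\sum_N\lambda^N\langle g^N,h\rangle$, and it vanishes if $\rho_g(h)=0$.
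\end{proof}

\subsection{Constructing a tower}
As in \cite{LS,LSY}, we impose relations in a sparse sequence of degrees and keep only two free blocks in between. Here the blocks are polynomials. At each step we insert into both blocks a polynomial annihilated by some $\rho_g$, and pad them until they are light again.

\begin{prop}\label{tower}
Let $\mu$ be a non-decreasing function with $\mu(n)\geq n^2$. Assume that $F$ is countable or that $\mu(n)/n^2$ is unbounded. Then there exist light substitutions $\varphi_0=\mathrm{id},\varphi_1,\varphi_2,\dots$ of degrees $1=q_0<q_1<\cdots$ such that:
\begin{enumerate}
\item $\varphi_{j+1}(R)\subseteq\varphi_j(R)$ and $q_{j+1}\geq q_j^2$;
\item $\gamma_{\varphi_{j+1}(R)}(n)\leq 552\,\mu(n)$ for $q_j\leq n<q_{j+1}$;
\item For every non-zero $g\in R_+$ there is $j$ with $\varphi_j(x),\varphi_j(y)\in\Ker\,\rho_g$.
\end{enumerate}
\end{prop}

\begin{proof}
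Suppose that $\varphi_j$ is given. We first choose a non-zero homogeneous polynomial $P_j$.

\textbf{Case I: $F$ is countable.} Enumerate the non-zero elements of $R_+$ as $g_0,g_1,\dots$, and let $\rho=\rho_{g_j}\circ\varphi_j\colon R\rightarrow M_d(F[\lambda])$. Let $e$ bound the degrees of the entries of $\rho(x),\rho(y)$. There are $N^2$ words of length $2N$ with exactly one $y$ in each half. Their images under $\rho$ lie in an $F$-space of dimension $d^2(2Ne+1)$. So for large $N$, some non-zero linear combination $P_j$ of these words satisfies $\rho(P_j)=0$.

\textbf{Case II: $F$ is uncountable.} Put $w_i=x^iyx^{j^2-i}$ for $0\leq i\leq j^2$, and let:
$$P_j=\sum_\sigma\operatorname{sgn}(\sigma)\,w_{\sigma(0)}\cdots w_{\sigma(j^2)}\neq 0,$$
summed over all permutations $\sigma$. An alternating multilinear polynomial in more than $d^2$ variables vanishes on $M_d(F[\lambda])$. Thus every homomorphism $R\rightarrow M_d(F[\lambda])$ with $d\leq j$ annihilates $P_j$. In this case we maintain the additional condition:
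\begin{equation}\label{room}
\|P_j\|^2q_j^2\leq\mu(q_j).
\end{equation}
It holds for $j=0$, as $P_0=y$.

\smallskip
In both cases write $P=P_j$ and $p=\deg P$. For a large power of two $M\geq 2p$, define:
$$\theta(z)=Px^{M-p}zx^{M-1}\quad(z=x,y),\qquad \varphi_{j+1}=\varphi_j\circ\theta,\qquad q_{j+1}=2Mq_j.$$
The elements $\varphi_{j+1}(x),\varphi_{j+1}(y)$ are linearly independent. By Lemma \ref{norm}, once $2M>\|\varphi_j(P)\|$ we have:
$$\|\varphi_{j+1}(z)\|\leq\|\varphi_j(P)\|+2M(2q_j-1)<2q_{j+1}.$$
So for large $M$ the substitution $\varphi_{j+1}$ is light and (1) holds. In Case II, $P_{j+1}$ does not depend on $M$, and $\mu(n)/n^2$ is unbounded along the powers of two. Hence we can also arrange \eqref{room} for $j+1$. Property (3) holds because $\varphi_{j+1}(x),\varphi_{j+1}(y)\in\varphi_j(P_j)R$.

It remains to prove (2). If $q_{j+1}/4<n<q_{j+1}$ then Lemma \ref{subst}, applied to $\varphi_{j+1}$, gives the bound $24q_{j+1}^2\leq 384n^2$. Otherwise $m=\lfloor n/q_j\rfloor$ satisfies $1\leq m\leq M/2$. In the image of a word under $\theta$, the copies of $P$ and of the letter $z$ are separated by runs of at least $M/2$ letters $x$. A factor of degree at most $m$ meets at most one of these copies, so it is a scalar multiple of a factor of $x^myx^m$ or of $Q=x^mPx^m$. Hence $\gamma_{\theta(R)}(m)\leq 3m^2+\gamma_Q(m)$, and Lemma \ref{subst}, applied to $\varphi_j$, gives:
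\begin{equation}\label{step}
\gamma_{\varphi_{j+1}(R)}(n)\leq 24q_j^2\bigl(3m^2+\gamma_Q(m)\bigr).
\end{equation}

In Case I, consider a non-zero factor $u^{-1}Qv^{-1}$ of degree at most $m$. If $u$ or $v$ contains $y$, the factor is a combination of words with at most one $y$, and these span a space of dimension at most $3m^2$. Otherwise $u,v$ are powers of $x$, and the factor retains both letters $y$. The two cuts then lie on opposite sides of the midpoint of $Q$, which leaves at most $m^2$ choices of $(u,v)$. Thus $\gamma_Q(m)\leq 4m^2$, and \eqref{step} is at most $168n^2$.

In Case II, Lemma \ref{norm} gives $\gamma_Q(m)\leq(2m+\|P\|+1)^2\leq 18m^2+2\|P\|^2$. By \eqref{room}, the right hand side of \eqref{step} is at most $504n^2+48\mu(q_j)\leq 552\mu(n)$.
\end{proof}

\begin{lem}\label{nilcrit}
Let $S$ be a set of homogeneous elements such that, for each $j$, all but finitely many elements of $S$ lie in $\varphi_j(R)$. Then $A_S^+$ is nil.
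\end{lem}

\begin{proof}
Given $0\neq g\in R_+$, take $j$ as in Proposition \ref{tower}(3). Let $N\geq 2q_j$ exceed the degrees of the elements of $S\setminus\varphi_j(R)$. By Lemma \ref{subst}, the homogeneous elements of $\Fac(S)$ of degree at least $N$ lie in $\Ker\,\rho_g$, so they are orthogonal to $g^N$. So are those of smaller degree, since $g^N$ has no terms of degree less than $N$. Hence $g^N\in\Fac(S)^\perp$.
\end{proof}

\begin{rem}
This already yields a nil algebra of quadratic growth over a countable field. Take $\mu(n)=n^2$ and $S=\{\varphi_j(x) : j\geq 0\}$. Then $A_S^+$ is nil and infinite-dimensional, and for $q_j\leq n<q_{j+1}$ we have $\gamma_S(n)\leq\sum_{i\leq j}4q_i^2+552n^2\leq 558n^2$.
\end{rem}

\section{Characterizing, realizing and approximating growth functions}\label{sec:realizing}

\subsection{The inequalities are necessary}

\begin{prop}\label{nec}
If a non-decreasing function $f$ is equivalent to the growth function $\gamma$ of a super-linear algebra, then $f$ satisfies \eqref{G}.
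\end{prop}

\begin{proof}
Let $f(n)\leq\gamma(Dn)$ and $\gamma(n)\leq f(Dn)$ for all $n$, and put $C=4D^2$. Fix $n$ and write $\Delta=f(Cn)-f(n)$. By Bergman's theorem:
$$\Delta\geq\gamma(4Dn)-\gamma(Dn)\geq 3Dn(Dn+2).$$
So $\Delta$ is at least each of $n^2$, $Dn$, $4$ and $\gamma'(4Dn)$. If $m\leq C$ then $f(mn)-f(n)\leq\Delta\leq\Delta^m$. If $m>C$ then $m\geq 5$, and by \eqref{subm}:
\begin{align*}
f(mn)-f(n)&\leq\Delta+\gamma(Dmn)-\gamma(4Dn)\\
&\leq\Delta+Dmn\,\gamma'(4Dn)^{\lceil m/4\rceil}\\
&\leq(m+1)\Delta^{1+\lceil m/4\rceil}\leq\Delta^m.
\end{align*}
The last step uses $m+1\leq 4^{m-1-\lceil m/4\rceil}$, valid for $m\geq 5$.
\end{proof}

\subsection{Constructing an algebra}
Let $f$ satisfy \eqref{G}, and let $\Delta,\mu$ be as in \eqref{mu}. Errors of order $\mu$ are absorbed by the equivalence, since for all $t\in\mathbb{N}$:
\begin{equation}\label{absorb}
f(n)+\Delta(n)+t\mu(n)\leq f(C^{t+1}n).
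\end{equation}
Put $\beta_k=\min_{1\leq i\leq k}\Delta(2^i)^{2^{k-i}}$. Then $\beta_k\geq 2^k$ and $\beta_{k+1}\leq\beta_k^2$, so Lemma \ref{sparse} provides $L,\ell_k,d_k$. Moreover:
\begin{equation}\label{beta}
\beta_k\leq\Delta(2^k),\qquad f(2^{k+1})-f(2^k)\leq\beta_k^2.
\end{equation}
For the second inequality, take $i$ attaining the minimum and apply \eqref{G} with $n=2^i$ and $m=2^{k+1-i}$.

\begin{prop}\label{real}\
\begin{enumerate}
\item There is a set $S$ of words with $\gamma_S\sim f$.
\item Suppose that $f\not\sim 2^n$, and that $F$ is countable or $\mu(n)/n^2$ is unbounded. Then there is a set $S$ of homogeneous elements such that $\gamma_S\sim f$ and $A_S^+$ is nil.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), let $\varphi_0=\mathrm{id}$, $q_0=1$ and $j(k)=0$ for all $k$. For (2), take the substitutions of Proposition \ref{tower}, and let $j(k)$ be the largest $j$ with $q_j^2\leq d_k$.

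\textbf{Choice of $S$.} With $q=q_{j(k)}$, put:
$$E_k=\varphi_{j(k)}\bigl(\B(d_k/q,\ell_k/q)\bigr).$$
This is a linearly independent set of elements of degree $\ell_k$. Since $d_k/q\geq\sqrt{d_k}$, Lemma \ref{sparse}(1) gives $|E_k|\geq\beta_k^2$. By Lemma \ref{norm}, each $h\in E_k$ has $\|h\|<2\ell_k$, so $\dim\Fac(h)\leq 4\ell_k^2$.

Put $N_0=0$. For $k=1,2,\dots$ choose a minimal subset $S_k\subseteq E_k$, possibly empty, such that:
$$N_k:=\dim\Fac(S_1\cup\cdots\cup S_k)\geq f(2^{k+1})-f(2).$$
This is possible by \eqref{beta}, because taking all of $E_k$ would increase the dimension by at least $|E_k|$. By minimality and induction, $N_k\leq f(2^{k+1})+4\ell_k^2$. Let $S=\bigcup_kS_k$.

\textbf{The lower bound.} We have $\gamma_S(\ell_k)\geq f(2^{k+1})-f(2)$. Since $f(Cn)-f(2)\geq f(n)$ for large $n$, it follows that $f\preceq\gamma_S$.

\textbf{The upper bound.} Let $n=2^k$ and $S'=\bigcup_{i\geq k}S_i$. Then:
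$$\gamma_S(n)\leq N_{k-1}+\gamma_{S'}(n)\leq f(n)+L^2n^2+\gamma_{S'}(n).$$
By \eqref{absorb}, it suffices to show that $\gamma_{S'}(n)\leq\Delta(n)+O(\mu(n))$. In (1) the elements of $S'$ are $d_k$-sparse words, so $\gamma_{S'}(n)\leq s(d_k,n)\leq 3n^2+\Delta(n)$ by \eqref{sparse0} and Lemma \ref{sparse}(2).

In (2), let $q_J\leq n<q_{J+1}$. The sets $S_i$ with $j(i)>J$ lie in $\varphi_{J+1}(R)$, so together they contribute at most $552\mu(n)$. Group the other sets $S_i$, $i\geq k$, by the value $j=j(i)\in[j(k),J]$. If $i$ is the least index in a group, then all elements of the group are images under $\varphi_j$ of $(d_i/q_j)$-sparse words. By Lemma \ref{subst}, the group contributes at most:
$$24q_j^2\,s(d_i/q_j,n/q_j).$$
\begin{itemize}
\item If $d_k\geq n$, this is at most $72n^2$ by \eqref{sparse0}. There are at most two groups, since $q_{j(k)+2}\geq q_{j(k)+1}^2>d_k\geq n$.
\item If $d_k<n$, then $n\geq 8$. Substituting $x\mapsto x^{q_j}$, $y\mapsto yx^{q_j-1}$ shows that $s(d_i/q_j,n/q_j)\leq s(d_k,n)\leq\beta_k^{1/2}$. Also $\sum_{j\leq J}24q_j^2\leq 32n^2\leq n^4\leq\beta_k^{1/2}$. So all groups together contribute at most $\beta_k\leq\Delta(n)$.
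\end{itemize}
Hence $\gamma_S\sim f$.

\textbf{Nilpotency of elements in (2).} By \eqref{G}, $f$ is at most exponential, and $f(C2^k)\geq\beta_k$. As $f\not\sim 2^n$, the non-increasing sequence $2^{-k}\log_2\beta_k$ tends to zero. Thus $d_k\rightarrow\infty$ and $j(k)\rightarrow\infty$, and Lemma \ref{nilcrit} applies.
\end{proof}

\begin{proof}[{Proof of Theorem \ref{char}}]
Combine Propositions \ref{nec} and \ref{real}(1), noting that \eqref{G} implies $f\succeq n^2$.
\end{proof}

\begin{proof}[{Proof of Theorem \ref{nil}}]
Golod's graded nil algebras \cite{Golod} exist over every field and have growth $\sim 2^n$. For all other $f$, part (1) is Proposition \ref{real}(2).

For (2), we may decrease $\omega$ so that it is non-decreasing and $\omega(n)\leq n$. Let $\widetilde f=f+\omega(n)n^2$ and $\widetilde\Delta(n)=\widetilde f(Cn)-\widetilde f(n)$. Then $\widetilde\Delta(n)\geq\Delta(n)+3\omega(n)n^2$, and for $m\geq 2$:
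$$\widetilde f(mn)-\widetilde f(n)\leq\Delta(n)^m+m^3n^3\leq\Delta(n)^m+(3n^2)^m\leq\widetilde\Delta(n)^m.$$
So $\widetilde f$ satisfies \eqref{G}, and (1) applies to it over every field. For the last assertion of the theorem take $f(n)=n^2$ and $\omega(n)=1+\log n$.
\end{proof}

\subsection{Submultiplicativity suffices up to an additive error term}

\begin{lem}\label{approx}
Let $f\colon\mathbb{N}\rightarrow\mathbb{N}$ be increasing and submultiplicative, and let $0<\delta\leq 1/2$. Then $f_\delta=f+nf^\delta+n^2$ satisfies \eqref{G}, and the corresponding function $\mu$ satisfies $\mu(n)\geq nf(n)^\delta$.
\end{lem}

\begin{proof}
Take an integer $C\geq 8/\delta$. Then:
$$\Delta:=f_\delta(Cn)-f_\delta(n)\geq nf(Cn)^\delta+255n^2.$$
This gives the bound on $\mu$, and leaves only the second inequality in \eqref{G} for $m>C$. For such $m$, submultiplicativity gives $f(mn)\leq f(Cn)^{2m/C}\leq\Delta^{m/4}$. Hence:
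$$f_\delta(mn)\leq 3m^2n^2f(mn)\leq m^2\Delta^{1+m/4}\leq\Delta^m.\qedhere$$
\end{proof}

\begin{proof}[{Proof of Theorem \ref{gaps}(1)}]
Take $\delta=\min\{\varepsilon,1\}/2$. Then $f\leq f_\delta\leq f+f^\varepsilon+2n^2\preceq f+f^\varepsilon+n^2$. Now apply Lemma \ref{approx} and Theorem \ref{char}.
\end{proof}

\section{Arbitrarily rapid gaps in the space of growth functions}\label{sec:gaps}

\subsection{Constructing a submultiplicative function}\label{subsec:f}
Like the function in \cite[Section~4]{G1}, ours alternates between exponential and nearly constant segments. Let $g$ be subexponential. Enlarging it, we may assume that it is non-decreasing. Put $n_0=0$, and choose $n_1,n_2,\dots$ with $j!\mid n_j$ and $n_{j+1}\geq 2(j+1)n_j$. Write:
$$U_j=2^{n_j/j!},\qquad G_j=(j+1)^2n_j^2+g\bigl((j+1)n_j\bigr).$$
Since $g$ is subexponential, we can take each $n_j$ so large that:
$$G_j^{\,j+2}\leq U_j\qquad\text{and}\qquad g(n)\leq 2^{n/(j+1)!}\ \text{ for all } n\geq n_j.$$
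Define $\psi$ as follows:
\begin{itemize}
\item For $jn_{j-1}\leq n\leq n_j$, take $\psi(n)=n/j!$;
\item For $n_j\leq n\leq(j+1)n_j$, take $\psi(n)=n_j/j!$.
\end{itemize}
Finally, put $f(n)=\lceil 2^{\psi(n)}\rceil+n^2$.

\begin{lem}\label{fsub}
The function $f$ is submultiplicative, and satisfies $f'(n)\geq n+1$, $f(n)\leq 3^n$ and $f\succeq g$.
\end{lem}

\begin{proof}
Since $\psi(n)/n$ is non-increasing, $\psi$ is subadditive. So $u=\lceil 2^\psi\rceil$ is submultiplicative. As $u\geq 2$:
$$f(m)f(n)\geq u(m+n)+2m^2+2n^2\geq f(m+n).$$
The next two claims hold because $u$ is non-decreasing and $f(1)=3$. On $[n_j,n_{j+1}]$ we have $\psi(n)\geq n/(j+1)!$, so $f(n)\geq g(n)$.
\end{proof}

\subsection{The interval contains no growth function}

\begin{proof}[{Proof of Theorem \ref{gaps}(2)}]
Take $f$ as above. Suppose that a growth function $\gamma$ satisfies $f(n)\leq\gamma(Dn)$ and $\gamma(n)\leq f(Dn)+g(Dn)$ for all $n$. Take $j\geq 2D^2$ and $n=n_j$. Then:
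$$U_j\leq\gamma(Dn)\leq\gamma(2Dn)\leq U_j+G_j,$$
so $\gamma'(2Dn)\leq G_j$. Also $2Djn\leq G_j$. By \eqref{subm}:
$$U_j^2\leq f\bigl(2(j+1)n\bigr)\leq\gamma\bigl(2D(j+1)n\bigr)\leq U_j+G_j+2Djn\,G_j^{\,j+1}\leq 3U_j.$$
This is impossible, since $U_j>3$.
\end{proof}

\begin{rem}
If $g(n)\geq n^3$, the gap contains the functions $f+\lceil n^s\rceil$ for $2\leq s\leq 5/2$. They are increasing, and they are submultiplicative because $f\geq 3$ and $(m+n)^s\leq 3m^s+3n^s$. Their values on the segments $[n_j,(j+1)n_j]$ show that they are pairwise inequivalent. So the holes contain non-empty open intervals for the order $\preceq$, above any given subexponential function.
\end{rem}

\section{Growth rates of prime algebras}\label{sec:prime}

\subsection{A two-sided isoperimetric inequality}
Let $A$ and $V$ be as in Theorem \ref{iso}. Every non-zero left ideal of $A$ is a faithful module, and hence is infinite-dimensional. The letters $W,X,Y,Z$ denote finite-dimensional subspaces of $A$. Put:
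$$\partial X=\dim(VX/X),\qquad \kappa(X)=\min\{\partial Y : Y\supseteq X\}.$$
Then $\kappa$ is monotone, $\kappa(0)=0$, and $\kappa(X)\geq 1$ for $X\neq 0$.

One-sided isoperimetric profiles of algebras were studied in \cite{DA}. The next lemma is a variant of the submodularity underlying Hamidoune's isoperimetric method; see \cite{BSZ} for its linear form.

\begin{lem}\label{submod}
Let $a\in A$, $X'=\{b\in X : ba\in Y\}$ and $Y'=Xa+Y$. Then $\dim X'+\dim Y'=\dim X+\dim Y$, and:
$$\partial X'+\partial Y'\leq\partial X+\partial Y,\qquad \kappa(X')+\kappa(Y')\leq\kappa(X)+\kappa(Y).$$
\end{lem}

\begin{proof}
The map $(b,c)\mapsto ba-c$ takes $X\oplus Y$ onto $Y'$, with kernel isomorphic to $X'$. It takes $VX\oplus VY$ onto $VY'$, with kernel containing a copy of $VX'$. This proves the first two statements. For the third, apply the second to subspaces containing $X$ and $Y$ which attain $\kappa(X)$ and $\kappa(Y)$.
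\end{proof}

\begin{lem}\label{strict}
If $X\neq 0$ then $\kappa(XV)>\kappa(X)$.
\end{lem}

\begin{proof}
Suppose that $\kappa(XV)=\kappa(X)=r$. Take $Y\supseteq XV$ with $\partial Y=r$, and put $Y_j=YV^j$ and $I=AYA$. We show that $A$ has linear growth.

\textbf{Step 1: $\partial Y_j\leq r$ for all $j$.} Let $a\in V^{j+1}$ and $Z\supseteq Y_j$. The subspace $\{b\in Y : ba\in Z\}$ contains $X$, so its boundary is at least $r=\partial Y$. By Lemma \ref{submod}, $\partial(Ya+Z)\leq\partial Z$. Starting from $Z=Y_j$ and letting $a$ run through a basis of $V^{j+1}$, we get $\partial Y_{j+1}\leq\partial Y_j$.

\textbf{Step 2: chains of left ideals.} We claim that there is no chain of left ideals $H_0\subseteq\cdots\subseteq H_{r+1}$ with elements $b_i\in IH_i$ such that $(Ab_i+H_{i-1})/H_{i-1}$ is infinite-dimensional for all $1\leq i\leq r+1$.

Suppose there is one. Since $IH_i\subseteq A(YA\cap H_i)$, we can take $W=Y_j$ so large that $b_i\in AW_i$ for all $i$, where $W_i=W\cap H_i$. The $r+2$ subspaces $(VW_i+W)/W$ form a chain in $VW/W$, whose dimension is at most $r$. So $VW_i\subseteq VW_{i-1}+W$ for some $i\geq 1$. Intersecting with $H_i$ gives $VW_i\subseteq H_{i-1}+W_i$. Thus $H_{i-1}+W_i$ is a left ideal which contains $b_i$ and is finite-dimensional modulo $H_{i-1}$, a contradiction.

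\textbf{Step 3: $I$ contains a regular element.} Suppose that $H_i/H_{i-1}$ admits a non-zero module homomorphism to $A$. By primeness, this homomorphism is non-zero on some $b_i\in IH_i$, and then $(Ab_i+H_{i-1})/H_{i-1}$ is infinite-dimensional. Such homomorphisms exist for a strictly increasing chain of left annihilators (use right multiplications), and for the partial sums of a direct sum of non-zero left ideals (use projections). By Step 2 both kinds of chains have bounded length, so $A$ is left Goldie. In a prime left Goldie ring every non-zero ideal contains a regular element \cite[Section~2.3]{MR}. Let $c\in I$ be regular.

\textbf{Step 4: linear growth.} Apply Step 2 to $H_i=Ac^{2(r+1-i)}$ and $b_i=c^{2(r+1-i)+1}$. Since $Ab_i/H_{i-1}\cong A/Ac$, we conclude that $A/Ac$ is finite-dimensional. The ascending left ideals $AY_j$ eventually contain $c$, so they stabilize. Choose $j,t\geq 1$ with $c\in V^tY_j$ and $Y_{j+1}\subseteq V^tY_j$. Multiplying on the right by $V^n$ gives:
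$$cV^n\subseteq V^tY_{j+n},\qquad Y_{j+n+1}\subseteq V^tY_{j+n}.$$
By Step 1, $\dim V^tY_i\leq\dim Y_i+r\dim V^{t-1}$ for all $i$. The second inclusion therefore gives $\dim Y_n=O(n)$, and the first gives $\dim V^n=\dim cV^n=O(n)$. This contradicts super-linearity.
\end{proof}

\begin{proof}[{Proof of Theorem \ref{iso}}]
We may assume that $W\neq 0$. We slice $W$ in the manner of a Harder--Narasimhan filtration. For real $\tau\geq 0$ put:
$$\nu_\tau(X)=\dim X-\tau\kappa(X),\qquad \Phi_W(\tau)=\max_{X\subseteq W}\nu_\tau(X).$$
The function $\Phi_W$ is a maximum of finitely many affine functions. It equals $\dim W$ at $\tau=0$ and vanishes for large $\tau$. Let $W_\tau\subseteq W$ be a maximizer of largest dimension. Then $\Phi_W$ has slope $-\kappa(W_\tau)$ at all but finitely many $\tau$, so:
\begin{equation}\label{coarea}
\dim W=\int_0^\infty\kappa(W_\tau)\,d\tau.
\end{equation}
The same holds for $WV$.

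Apply Lemma \ref{submod} to $X=W_\tau$, $Y=(WV)_\tau$ and $a\in V$. It gives $\nu_\tau(X')+\nu_\tau(Y')\geq\nu_\tau(X)+\nu_\tau(Y)$, where $X'\subseteq W$ and $Y\subseteq Y'\subseteq WV$. So $Y'$ is also a maximizer, and hence $Y'=Y$. Thus $W_\tau V\subseteq(WV)_\tau$, and in particular $\kappa((WV)_\tau)\geq\kappa(W_\tau)$ for all $\tau$.

If $\tau<\dim W/\partial W$ then $\nu_\tau(W)>0$, so $W_\tau\neq 0$. For such $\tau$, Lemma \ref{strict} gives $\kappa((WV)_\tau)\geq\kappa(W_\tau)+1$. By \eqref{coarea}:
$$\dim WV-\dim W\geq\frac{\dim W}{\partial W}.\qedhere$$
\end{proof}

\begin{rem}
Equality occurs in the primitive algebra $F\langle x,y\rangle/(xy-1)$, for $V=\Span\{1,x,y\}$ and $W=\Span\{y^i(1-yx)x^j : i<k,\ j<l\}$. The algebra $F[x]$ shows that super-linearity is needed.
\end{rem}

\begin{cor}\label{sqrt}
If $A$ is prime and super-linear and $f\preceq\gamma_A$, then $(\sqrt f+n)^2\preceq\gamma_A$.
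\end{cor}

\begin{proof}
Taking $W=V^n$ gives $\gamma_A(n+1)\geq\gamma_A(n)+\sqrt{\gamma_A(n)}$, so $\sqrt{\gamma_A(n+1)}\geq\sqrt{\gamma_A(n)}+\frac13$. If $f(n)\leq\gamma_A(Dn)$, it follows that $\sqrt{f(n)}+n\leq\sqrt{\gamma_A((D+3)n)}$.
\end{proof}

\subsection{Constructing a primitive algebra}

\begin{prop}\label{primitive}
Let $f\colon\mathbb{N}\rightarrow\mathbb{N}$ be increasing and submultiplicative, and let $\alpha(n)=\sqrt{f(n)}+n$. Then there is a primitive algebra $A$ with $\gamma_A\sim\alpha^2$.
\end{prop}

\begin{proof}
Since $\alpha(2n)\leq f(n)+2n\leq\alpha(n)^2$, Lemma \ref{sparse} applies to $\beta_k=\alpha(2^k)$. For $k=1,2,\dots$ choose a minimal subset:
$$S_k\subseteq x^{\ell_k}\B(d_k,\ell_k)x^{\ell_k}$$
such that the set $T_k$ of prefixes of words from $S_1\cup\cdots\cup S_k$ satisfies $2|T_k|\geq\beta_k$. This is possible by Lemma \ref{sparse}(1). Each word of $S_k$ has $3\ell_k+1$ prefixes, so by minimality and induction:
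$$\beta_k\leq 2|T_k|\leq\beta_k+8\ell_k.$$
Let $T=\bigcup_kT_k$, and let $\overline T$ be a disjoint copy of $T$. Consider the labelled graph on $T\cup\overline T$ with the following edges:
\begin{itemize}
\item $t\xrightarrow{a}ta$ and $\overline{ta}\xrightarrow{\bar a}\bar t$, for $a\in\{x,y\}$ and $ta\in T$;
\item $t\xrightarrow{z}\bar t$, for $t\in\bigcup_kS_k$;
\item $\bar 1\xrightarrow{e}1$, where $1$ is the empty word.
\end{itemize}
Each of the six labels defines a partial injection of the vertex set, and thus an operator on the vector space with this basis. Let $A$ be the algebra generated by these operators. A word in the labels acts as zero unless it labels a path. A word containing $e$ labels at most one path, so it acts as zero or as a matrix unit.

Any two vertices of $T_k\cup\overline{T}_k$ are joined, in either order, by a path through $e$ of length at most $12\ell_k+3$. So $A$ contains all matrix units, and its defining module is simple and faithful. Moreover $\gamma_A(12\ell_k+3)\geq\beta_k^2$, so $\alpha^2\preceq\gamma_A$.

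For the upper bound, let $n=2^k$ and note that $n\leq\beta_k$. A path of length at most $n$ through $e$ visits only vertices $t,\bar t$ with $|t|\leq n$. Such a word $t$ lies in $T_k$ or is a power of $x$. So the number of operators given by these paths is at most:
$$(2|T_k|+2n+2)^2=\beta_k^2+O(n\beta_k).$$
A path avoiding $e$ is part of the path from $1$ to $\bar 1$ through the edge $t\rightarrow\bar t$, for some $i$ and some $t\in S_i$.
\begin{itemize}
\item Let $i\leq k$. Each $t\in S_i$ gives at most $49\ell_i^2$ labels. Distinct words of $S_i$ have distinct prefixes of each length greater than $2\ell_i$, so $\ell_i|S_i|\leq|T_k|$. The total is at most $49|T_k|\sum_{i\leq k}\ell_i=O(n\beta_k)$.
\item Let $i>k$. A label of length at most $n$ is a $d_k$-sparse word in $x,y$ or in $\bar x,\bar y$, or has the form $x^pz\bar x^{p'}$. The total is at most $2s(d_k,n)+n^2=O(n\beta_k)$, by \eqref{sparse0} and Lemma \ref{sparse}(2).
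\end{itemize}
Thus $\gamma_A(n)\leq(\beta_k+Kn)^2\leq\alpha((K+1)n)^2$ for an integer $K$ independent of $k$.
\end{proof}

\begin{proof}[{Proof of Theorem \ref{prime}}]
Combine Proposition \ref{primitive} and Corollary \ref{sqrt}, and recall that primitive algebras are prime.
\end{proof}

\subsection{Growth rates which exclude primeness}

\begin{proof}[{Proof of Corollary \ref{cor}}]
(1) Take $f\succeq g$ from Subsection \ref{subsec:f}, and note that $f(n_j)\geq U_j\geq n_j^{2j}$. By Lemma \ref{approx} and Theorem \ref{nil}(1), over any field $f_{1/4}=f+nf^{1/4}+n^2$ is equivalent to the growth of a nil algebra. If it were equivalent to the growth of a prime algebra, Corollary \ref{sqrt} would give $(\sqrt{f(n)}+n)^2\leq f_{1/4}(Dn)$ for some $D$ and all $n$. At $n=n_j$ with $j$ large, this implies:
$$U_j+2n_j\sqrt{U_j}\leq U_j+2D^2n_j^2+Dn_j(2U_j)^{1/4},$$
which is false.

(2) If $f\succeq n^2$ then $n=O(\sqrt f)$, so $(\sqrt f+n)^2$ and $f_{1/2}$ both lie between $f$ and a constant multiple of $f$. The first is realized by Proposition \ref{primitive}. The second has $\mu(n)\geq n\sqrt{f(n)}$, so Theorem \ref{nil}(1) applies to it if $F$ is countable or $f(n)/n^2$ is unbounded.
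\end{proof}

In the graded case, growth can even force the existence of nilpotent ideals \cite[Theorem~1.7]{G1}. We end by showing that this does not happen without a grading. So `prime' cannot be weakened to `semiprime' in Theorems \ref{iso} and \ref{prime}.

\begin{prop}
Every function $f$ satisfying \eqref{G} is equivalent to the growth of a subdirect product of matrix algebras over $F$.
\end{prop}

\begin{proof}
Take $\beta_k,d_k,\ell_k$ as in Section \ref{sec:realizing}. A \textit{cycle of level $k$} is a directed cycle labelled by a word $c=zx^{d_k}w$ with $w\in\B(d_k,\ell_k)$. Its length is at most $2\ell_k$. For $k=1,2,\dots$ choose a minimal set of cycles of level $k$ such that the sum $N_k$ of the squared lengths of all cycles chosen so far is at least $f(2^{k+1})-f(2)$. As before, this is possible by \eqref{beta}, and $N_k\leq f(2^{k+1})+4\ell_k^2$.

Let $A$ be generated by the operators $x,y,z$ on the disjoint union of these cycles. The word $cz$ labels exactly one path, so it acts as a matrix unit. Hence $A$ contains the full matrix algebra of each cycle, it is a subdirect product of these algebras, and $\gamma_A(6\ell_k+1)\geq N_k$. So $f\preceq\gamma_A$.

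Let $n=2^k$. Restriction to the cycles of level at least $k$ has a kernel of dimension at most $N_{k-1}$. On those cycles, a label of length at most $n$ contains $z$ at most once, and becomes $d_k$-sparse when $z$ is replaced by $y$. There are at most $6n^2$ such labels if $d_k\geq n$, and at most $(n+1)\beta_k^{1/2}\leq\Delta(n)$ otherwise. Thus $\gamma_A(n)\leq f(n)+\Delta(n)+O(n^2)$, and $\gamma_A\preceq f$ by \eqref{absorb}.
\end{proof}

\end{document}
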